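# Permanent merging of slowly colliding quantum droplets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Experiments and simulations show that two quantum droplets merge when they collide below a critical velocity, but they follow the collision only for a finite time. We prove that, for an open and dense set of equations of state, slow in-phase head-on collisions in the lossless three-dimensional Gross-Pitaevskii equation end in permanent merging. A fixed ball around the center of mass retains more than half of the atoms at all later times, and more than 84% of them in the liquid regime. The set contains equations that differ from the Lee-Huang-Yang one only below an arbitrarily small density. The proof combines an exact energy balance with a lower bound on the emission of fast atoms. Whether the unmodified equation belongs to the set remains open.

---

Two self-bound objects can stick together only if they dispose of the energy of their relative motion. Ordinary liquid drops have viscosity for this purpose [1]. A conservative wave equation has none, and energy stored in vibrations may later break the pair apart. In the integrable nonlinear Schrödinger equation, for example, two incoming solitons always separate again, however slowly they meet [2].

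Quantum droplets, which are stabilized by the Lee-Huang-Yang (LHY) energy [3], pose this question in three dimensions. Ferioli *et al.* [4] observed merging below a critical velocity, reproduced it in simulations, and estimated the threshold from the binding and surface energies. Later simulations examined other density functionals and the role of the Weber number [5,6]. For nearly one-dimensional solitons, Khaykovich and Malomed [7] estimated the threshold by equating the radiated and kinetic energies.

The rigorous results known to us concern other outcomes: fast solitons that cross each other [8], weak interaction for a limited time [9], and rebound at opposite phases in one dimension [10]. Solitons that arrive with zero asymptotic speed were constructed in [11], but not followed through their collision. We know of no proof that a collision of three-dimensional Schrödinger solitons ends in permanent capture. In this Letter we give one for generic equations of state. It uses no small coupling, no integrable limit, and no description of the violent stage of the collision.

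In the rescaled units of [3,4] the model is

$$i\partial_t\psi=-\tfrac12\Delta\psi+\mathcal N(\psi),\qquad \mathcal N(\psi)=W'(|\psi|^2)\psi ,\tag{1}$$

with $W_{\rm LHY}(n)=-\frac32n^2+n^{5/2}$. We allow any real $W$ with $W(0)=W'(0)=0$ and $\liminf_{n\to\infty}n^{-5/2}W(n)>0$ for which $\mathcal N\in C^2(\mathbb R^2)$ and

$$\|W\|_*=\sup_{\zeta\in\mathbb C}\frac{|D^2\mathcal N(\zeta)|}{1+|\zeta|^2}<\infty .$$

This norm defines the topology. Solutions in $H^1$ are global and conserve $M=\int|\psi|^2$ and $E=\int\frac12|\nabla\psi|^2+W(|\psi|^2)$ [12].

Let $\mathcal E(m)$ be the infimum of $E$ at $M=m$. We call $(W,N)$ *regular* if $\mathcal E(N)<0$ and the minimizer $Q$ is nondegenerate and unique up to translations and phase. For $W_{\rm LHY}$ this holds for all but finitely many $N$ above the binding threshold (see the Supplementary Information). We denote the chemical potential by $-\omega=-\kappa^2/2$ and define

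$$S_{z,p}=S_++S_-,\qquad S_\pm=e^{ip(\pm x_1-z)}Q_\pm,\qquad Q_\pm=Q(x\mp z\mathbf e_1).$$

The initial state consists of two in-phase droplets of $N$ atoms each, approaching with speed $v$:

$$\psi(0)=S_{L,-v},\qquad L\ge\kappa^{-1}\ln(1/v).\tag{2}$$

The condition on $L$ makes their interaction energy negligible compared with their kinetic energy. The solution is *symmetric*, meaning even in $x_1$ and invariant under rotations about the $x_1$ axis. Finally, set

$$m_*=\min\{m\in(0,2N]:\ \mathcal E(m)+2\mathcal E(N-m/2)\le2\mathcal E(N)\}.$$

**Theorem.** *There is an open and dense subset $\mathcal G$ of the regular pairs with the following properties.*

*(a) If $(W,N)\in\mathcal G$ and $m<m_*$, there are $v_0,R>0$ such that every solution of (1), (2) with $0<v\le v_0$ satisfies*

$$\int_{|x|<R}|\psi(t,x)|^2dx\ge m\quad\text{for all sufficiently large }t .$$

*(b) One always has $m_*>N$. For every large $N$ and every $W$ close enough to $W_{\rm LHY}$, one has $m_*>0.84\times2N$.*

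*(c) If $(W_{\rm LHY},N)$ is regular and $n_0>0$, then $\mathcal G$ contains pairs $(W,N)$ arbitrarily close to it with $W'(n)=W'_{\rm LHY}(n)$ for all $n\ge n_0$.*

The theorem follows from three lemmas, all proved in the Supplementary Information. The first is an energy balance between a central cloud $u$, a free wave $\phi$, and the fragments that leave in mirror pairs.

**Lemma 1.** *Let $u_j$ be symmetric, with $M(u_j)\to M$ and $E(u_j)\to E$. Suppose that $t_j\to\infty$, $u_j\rightharpoonup u$ and $e^{-it_j\Delta/2}u_j\rightharpoonup\phi$ weakly in $H^1$. Then*

$$E\ge\mathcal E(\|u\|_2^2)+\tfrac12\|\nabla\phi\|_2^2+2\,\mathcal E\Big(\tfrac12\big(M-\|u\|_2^2-\|\phi\|_2^2\big)\Big).\tag{3}$$

The second lemma controls the approach. It involves the interaction potential $U(z)=-\int\mathcal N(Q_+)Q_-$ and the quantities

$$\sigma(z)^2=v^2+\tfrac2N\big(U(z)-U(L)\big),\qquad b(z)=e^{-7\kappa z/4}.$$

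**Lemma 2.** *Every regular pair has a neighborhood $\mathcal V$ and constants $D,C$ such that the following holds on $\mathcal V$ for small $v$. Up to a finite time at which $z=D$, the solution of (1), (2) has the form $\psi=e^{i\gamma}(S_{z,p}+\varepsilon)$, with $z(0)=L$ and*

$$\|\varepsilon\|_{H^1}^2\le\sigma b,\qquad|p+\sigma|,\ |\dot z+\sigma|\le\tfrac12\sigma\le\tfrac13,\qquad|\dot p|+|\dot\gamma|\le C.\tag{4}$$

A *zero-speed collision* is a global symmetric solution $\Psi$ that satisfies (4) for $t\le0$, with $z(0)=D$ and $\sigma^2=2U/N$. It *radiates* if the weak limit $\phi^+$ of $e^{-it\Delta/2}\Psi(t)$ as $t\to+\infty$ is nonzero. Let $\mathcal G_{\mathcal V}$ be the set of pairs in $\mathcal V$ all of whose zero-speed collisions radiate, and let $\mathcal G$ be the union of these sets.

**Lemma 3.** *Let $(W_0,N)\in\mathcal V$, with $\mathcal N_0$ smooth and zero near $\zeta=0$. There is $\beta\in C_c^\infty(0,\infty)$, supported as close to $0$ as we wish, such that the equation of state defined by*

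$$W_\lambda'(n)=W_0'(n)+\lambda^{-12}\beta(n)\cos\lambda n$$

*satisfies $(W_\lambda,N)\in\mathcal G_{\mathcal V}$ for all large $\lambda$.*

The mechanism is the following. During the approach the density has a saddle at the midpoint, where it grows at some rate $\alpha$. The ripple in $W'$ turns this growth into a source of frequency $\lambda\alpha$, coherent over a length $\lambda^{-1/2}$. That length matches the wavelength of free atoms of energy $\lambda\alpha$, which are therefore emitted. Those moving away from the axis leave too quickly for the later dynamics to cancel them. The idea of detecting radiation while the solitons are still far apart was used for the wave equation in [13].

*Proof of the Theorem.* The Supplementary Information shows that zero-speed collisions are weakly compact, even when $(W,N)$ varies, and that $\phi^+$ is weakly continuous. Hence the failure to radiate is a closed condition, and $\mathcal G$ is open.

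Every allowed $\mathcal N$ is odd, so it vanishes at $0$ together with its first two derivatives. Cutting it off near $0$ and smoothing it elsewhere therefore changes $W$ arbitrarily little. Since $\|W_\lambda-W_0\|_*\to0$, Lemma 3 gives density. It also gives (c), because $\mathcal N_{\rm LHY}$ needs no smoothing away from $0$.

Suppose that (a) fails, and measure time from the moment at which $z=D$. Then there are solutions $\psi_j$ with $v_j\to0$, and $R_j,t_j\to\infty$, such that $\psi_j(t_j)$ has fewer than $m$ atoms in $|x|<R_j$. Along a subsequence, $\psi_j$ converges to a zero-speed collision, and

$$e^{-it_j\Delta/2}\psi_j(t_j)\rightharpoonup\phi^+\ne0,\qquad\psi_j(t_j)\rightharpoonup u,\qquad m':=\|u\|_2^2\le m .$$

Apply (3) with $M=2N$ and $E=2\mathcal E(N)$. Since $\mathcal E$ is nonincreasing and $\nabla\phi^+\neq0$, we obtain

$$\mathcal E(m')+2\mathcal E(N-m'/2)<2\mathcal E(N).$$

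This excludes $m'=0$, so $m'\ge m_*>m$, a contradiction. Part (b) is proved in the Supplementary Information. ∎

Some limits of the result should be noted. The theorem places the unmodified LHY equation in the closure of $\mathcal G$, without deciding whether it lies in $\mathcal G$. For that equation, Lemmas 1 and 2 hold as stated and reduce permanent merging to the single condition $\phi^+\neq0$. The proof gives no numerical value of $v_0$, so it does not establish the $N^{-1/6}$ law proposed in [4]. We also assume exact symmetry and no three-body losses, and we do not show that the merged cloud relaxes to a ground state.

In conclusion, for a generic equation of state the critical velocity for permanent merging is strictly positive, and a definite majority of the atoms stays bound. Spontaneous emission of atoms supplies the required irreversibility. Natural next steps are to compute $\phi^+$ for the LHY equation and to treat a small relative phase.

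## SUPPLEMENTARY INFORMATION

We write $(f,h)=\int f\bar h$, $\langle f,h\rangle=\mathrm{Re}(f,h)$, $\langle x\rangle=(1+|x|^2)^{1/2}$ and $x_\perp=(x_2,x_3)$. The bounds

$$|D^j\mathcal N(\zeta)|\le C(|\zeta|^{2-j}+|\zeta|^{4-j})\quad(j=0,1,2),\qquad W(n)\ge-Cn$$

hold locally uniformly in $W$. In particular, $E$ and $M$ control the $H^1$ norm.

### Ground states and the retained fraction

Spreading a state shows that $\mathcal E\le0$. The dilation $u(\theta^{-1/3}x)$ multiplies the mass and potential energy by $\theta$, and the kinetic energy by $\theta^{1/3}$. Hence $\mathcal E(m)/m$ is nonincreasing, and strictly decreasing where it is negative. The function $\mathcal E$ is continuous in $(W,m)$.

For $0<m\le N$ it follows that $\mathcal E(m)+2\mathcal E(N-m/2)>2\mathcal E(N)$, while $\mathcal E(2N)\le2\mathcal E(N)$. Thus $m_*$ exists, exceeds $N$, and is lower semicontinuous in $(W,N)$.

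The minimizer $Q$ is positive and radial, and Pohozaev's identity gives $\omega N=\frac13\|\nabla Q\|_2^2-\mathcal E(N)>0$. By nondegeneracy we mean that $\mathcal L=-\frac12\Delta+\omega+D\mathcal N(Q)$ satisfies

$$\langle\mathcal L\eta,\eta\rangle\ge c\|\eta\|_{H^1}^2\quad\text{for }\eta\perp Q,\ iQ,\ x_1Q,\ x_2Q,\ x_3Q.\tag{5}$$

Regularity is an open condition. Indeed, minimizers of nearby pairs converge to $Q$ up to symmetries, by concentration compactness [14]. The implicit function theorem then makes them unique and continuous in $(W,N)$, and (5) persists.

For $W_{\rm LHY}$ we use the following results of Lewin and Rota Nodari [15].

- For each $\omega\in(0,\frac12)$ the positive solution is unique, and the kernel of $\mathcal L$ comes only from the symmetries.
- Its mass $M(\omega)$ is analytic and has no critical points near either endpoint. Moreover, $(\frac12-\omega)^3M(\omega)$ has a positive limit as $\omega\to\frac12$.
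- The minimizer is unique for all but finitely many masses at which it exists.

For such a minimizer, (5) holds whenever $M'(\omega)\ne0$ [16]. This gives the claimed regularity.

Integrating $\mathcal E'=-\omega$ gives $\mathcal E(m)=-m/2+(E_S+o(1))m^{2/3}$ with $E_S>0$. Every limit point $x\in[\frac12,1]$ of $m_*/2N$ as $N\to\infty$ therefore obeys

$$x^{2/3}+2^{1/3}(1-x)^{2/3}\le2^{1/3}.$$

The left side is concave and equals $2^{1/3}<1.260$ at $x=0$, while it exceeds $1.261$ at $x=0.84$. Hence $x>0.84$, and lower semicontinuity completes the proof of (b).

The radial equation gives $Q\sim Ae^{-\kappa r}/r$ with $A>0$, and $|\nabla Q|\le CQ$. The Green function $e^{-\kappa r}/2\pi r$ gives $2\pi A=-\int\mathcal N(Q)e^{\kappa x_1}$. Consequently

$$U(z)\sim\pi A^2e^{-2\kappa z}/z,\tag{6}$$

locally uniformly in $(W,N)$.

### Energy balance

For axisymmetric $u$, $R\ge1$ and $2\le s<\infty$,

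$$\int_{|x_\perp|>R}|u|^s\le C_sR^{1-s/2}\|u\|_{H^1}^s.\tag{7}$$

To see this, apply the two-dimensional Sobolev inequality in the variables $(x_1,|x_\perp|)$ on strips of unit width, and sum.

*Proof of Lemma 1.* Put $r_j=u_j-u-e^{it_j\Delta/2}\phi$. The three pieces are asymptotically orthogonal in $L^2$ and in $\dot H^1$, and the free wave tends to zero in $L^3\cap L^5$. The Brezis-Lieb lemma [17] gives

$$E=E(u)+\tfrac12\|\nabla\phi\|_2^2+E(r_j)+o(1),\qquad M(r_j)\to M-\|u\|_2^2-\|\phi\|_2^2 .$$

Choose mirror-image cutoffs $\chi_\pm(x_1)$ with $\chi_+^2+\chi_-^2=1$, varying only in $|x_1|\le\ell$. On that slab $r_j\to0$ in $L^3\cap L^5$, by Rellich's theorem and (7). Therefore

$$E(r_j)\ge E(\chi_+r_j)+E(\chi_-r_j)-C\ell^{-2}-o(1).$$

Each $\chi_\pm r_j$ has mass $M(r_j)/2$. Letting $j\to\infty$ and then $\ell\to\infty$ proves (3). ∎

### Approach of the two droplets

We use modulation theory [16,18] with a localized momentum, in the manner of [19]. Put $q=e^{-\kappa z}$ and $\|\cdot\|=\|\cdot\|_{H^1}$. The symbol $\delta$ denotes a bound $Cz^Cq^2$, where $C$ may change from line to line. Thus

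$$\int Q_+Q_-+\|Q_+Q_-\|_2+|U'|\le\delta,\qquad\int(Q_+Q_-)^{3/2}\le q\delta,$$

and the same bounds hold with polynomial weights.

Take $D$ large, $v$ small and $D\le z\le L$. By (2) and (6), $\sigma^2\asymp v^2+q^2/z$. Hence

$$\delta\le b/z,\qquad b\ll\sigma\ll1,\qquad q\delta+b^2\le\sigma\delta,\qquad\delta^2\le\sigma^2\delta .$$

Write $y=x-z\mathbf e_1$ and $\varepsilon=e^{ipy_1}\eta(y)$. The implicit function theorem fixes $\gamma,z,p$ through the conditions $\eta\perp iQ,\ y_1Q,\ i\partial_1Q$. Orthogonality to $y_2Q$ and $y_3Q$ follows from symmetry. We assume

$$\|\varepsilon\|^2\le\sigma b,\qquad|p+\sigma|\le\sigma/4,\tag{8}$$

which holds at $t=0$, and improve both bounds. Mass conservation gives $|\langle\eta,Q\rangle|\le C\|\varepsilon\|^2+\delta$.

*Parameters.* Let $u=S_++\varepsilon$ and $\mu=(\dot\gamma-\omega+p^2/2-p\dot z,\ \dot p,\ \dot z-p)$. The function $e^{i\gamma}u$ solves (1) with an additional source $e^{i\gamma}(J+J_-)$, where

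$$J=\mathcal N(u+S_-)-\mathcal N(u)-\mathcal N(S_-),\qquad|J_-|\le C|\mu|\langle x+z\mathbf e_1\rangle Q_- .$$

Here $J_-$ is the error made by $e^{i\gamma}S_-$ in (1), and $|J|\le CQ_-(|u|+|u|^3)$. Equivalently,

$$i\partial_t\eta=\mathcal L\eta+O(|\eta|^2+|\eta|^4)+(\mu_1+\mu_2y_1+i\mu_3\partial_1)(Q+\eta)+e^{-ipy_1}(J+J_-).$$

Pair this equation with $Q$, $\partial_1Q$ and $iy_1Q$. The left side vanishes, and the coefficients of $\mu_1,\mu_2,\mu_3$ are $N,-N/2,-N/2$ to leading order. In the last pairing the linear term vanishes too, since $\mathcal L(iy_1Q)=-i\partial_1Q$. Hence

$$|\mu|\le C\|\varepsilon\|+\delta,\qquad|\dot z-p|\le C\|\varepsilon\|^2+\delta.\tag{9}$$

*Momentum.* Let $\varphi$ be a smooth function of $x_1/z$, equal to $0$ for $x_1\le-0.9z$ and to $1$ for $x_1\ge-0.8z$. Define $P=\int\varphi\,\mathrm{Im}(\bar u\partial_1u)$. Where $\varphi\ne1$, the $H^1$ norm of $S_+$ is at most $b$. The orthogonality conditions then give

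$$|P-Np|\le C\|\varepsilon\|^2+\sigma\delta.\tag{10}$$

The derivatives of $\varphi$ are $O(1/z)$, so the local momentum law reads

$$\dot P=O\big((\|\varepsilon\|^2+b^2)/z\big)+\langle J+J_-,\,2\varphi\partial_1u+u\partial_1\varphi\rangle .$$

Put $I=\mathcal N(S_++S_-)-\mathcal N(S_+)-\mathcal N(S_-)$. Taylor's formula gives

$$|I|\le CQ_+Q_-,\qquad|J-I|\le CQ_-(|\varepsilon|+|\varepsilon|^3),$$

$$|I-D\mathcal N(S_+)S_-|\le CQ_-\min(Q_+,Q_-).$$

On the support of $\varphi$ we have $Q_-\le Cq^{1/10}$. Using (9), the source term therefore equals $2\langle I,\partial_1S_+\rangle$ up to $O(\|\varepsilon\|^2/z+\sigma\delta)$. Moreover,

$$2\langle I,\partial_1S_+\rangle=2\langle\partial_1\mathcal N(S_+),S_-\rangle+O(q\delta)=U'(z)+O(\sigma\delta).$$

Thus

$$|\dot P-U'(z)|\le C\|\varepsilon\|^2/z+\sigma\delta.\tag{11}$$

*Energy.* Let $\mathcal A=E+\omega M$. The equation for $Q$ and the overlap bounds give

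$$\mathcal A(S_{z,p})=2\mathcal A(Q)+Np^2-2U(z)+O(\sigma\delta).$$

Expand $\mathcal A(S_{z,p}+\varepsilon)$ in $\varepsilon$. The linear term is $2\langle I,\varepsilon\rangle+2p^2\langle\eta,Q\rangle$. After localizing (5) around each droplet, the quadratic term is at least $c\|\varepsilon\|^2-C\langle\eta,Q\rangle^2$. The remainder is $O(\|\varepsilon\|^3)$. Conservation of $\mathcal A$ yields

$$c\|\varepsilon\|^2\le N(\sigma^2-p^2)+\sigma\delta.\tag{12}$$

*Closing the estimates.* Set $Y=N\sigma^2-P^2/N$. By (8)–(11),

$$|\dot Y|=\big|2U'(\dot z-P/N)-2(P/N)(\dot P-U')\big|\le C\sigma^2b/z,$$

and $|Y(0)|\le\sigma^2\delta$. By (9), $\dot z\le-\sigma/2$. Also, $\sigma(z')\le C\sigma(z)$ for $z'\ge z$. Integrating in $z$ gives $|Y|\le C\sigma b/z$. Equations (10) and (12) now give

$$\|\varepsilon\|^2+|p^2-\sigma^2|\le C(z^{-1}+\sigma)\,\sigma b .$$

This strictly improves (8). Since $\dot z\le-cv$, the value $z=D$ is reached in finite time, and Lemma 2 follows. ∎

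### Compactness and the emitted wave

For a solution bounded in $H^1$, the source $F=\mathcal N(\psi)$ is bounded in $W^{1,1}$. For every Schwartz function $h$,

$$\Big|\frac d{dt}(\psi,e^{it\Delta/2}h)\Big|=|(F,e^{it\Delta/2}h)|\le C_h\langle t\rangle^{-3/2}.\tag{13}$$

The weak limits $\phi^\pm$ of $e^{-it\Delta/2}\psi(t)$ as $t\to\pm\infty$ therefore exist, with a uniform rate. This way of extracting the radiation follows Tao [20].

For a zero-speed collision, (4) gives $z\to\infty$, $p\to0$ and $\|\varepsilon\|\to0$ as $t\to-\infty$. Hence $M=2N$ and $E=2\mathcal E(N)$. Since $S_{z,p}$ is bounded in $L^1$, we also have $\phi^-=0$.

Now take either solutions of (2) with $v\to0$, shifted so that $z(0)=D$, or zero-speed collisions of a sequence of pairs converging in $\mathcal V$. They are bounded in $L^\infty H^1\cap W^{1,\infty}H^{-1}$, and their parameters are uniformly Lipschitz. A subsequence converges weakly in $H^1$ at every time. The limit solves (1), is a strong solution by uniqueness in $L^\infty H^1$ [12], and inherits (4). It is thus a zero-speed collision.

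By (13), the waves $\phi^+$ converge weakly to the wave emitted by the limit. So does $e^{-it_j\Delta/2}\psi_j(t_j)$ for any $t_j\to\infty$.

### Smoothness before contact

Let $\Psi$ be a zero-speed collision and $F=\mathcal N(\Psi)$. Since $\phi^-=0$,

$$\Psi(t)=-i\int_{-\infty}^0e^{-i\tau\Delta/2}F(t+\tau)\,d\tau.\tag{14}$$

*Hölder bound.* The part $\tau<-1$ is bounded in $W^{1,\infty}$ by the dispersive estimate. On unit time intervals, Strichartz estimates bound $\Psi$ in $L^5_tW^{1,30/11}\subset L^5_tL^{30}$. This bounds $F$ in $L^{5/3}_tW^{1,5/3}$. The dispersive kernel $|\tau|^{-3/10}$ then bounds the part $\tau>-1$ in $W^{1,5/2}\subset L^{15}$.

It follows that $\Psi$ is bounded in $L^{15}$, and $F$ in $W^{1,4/3}$. The kernel $|\tau|^{-3/4}$ now bounds the part $\tau>-1$ in $W^{1,4}$. Hence $\Psi(t)$ is bounded in $C^{1/4}$, uniformly in $t$ and on $\mathcal V$.

*Support of the source.* For $t\le0$, the mass in $|x|>R_0+z(t)$ tends to zero uniformly as $R_0\to\infty$. For $t\le T\ll0$ this follows from (4). For $T\le t\le0$, the continuity equation limits the additional mass to $C|T|/R_0$. By the Hölder bound, $|\Psi|$ is uniformly small in that region.

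Assume from now on that $\mathcal N$ vanishes below a fixed density. Then $F(t)$ is supported in $|x|\le R_0+z(t)$ for some fixed $R_0$.

*Gain of derivatives.* For a Schwartz function $h$, put $h_\tau=e^{i\tau\Delta/2}h$ and

$$T^h_\tau f(\xi)=\int f(x)\,e^{-i\xi\cdot x}\,\overline{h_\tau(x-\tau\xi)}\,dx .$$

Suppose that $|\tau|\le1$ and that $f$ is supported in a ball of radius $O(R)$ about the origin. On that ball, $h_\tau(x-\tau\xi)$ and its derivatives decay rapidly in $\tau\xi$. Hence, for every $l$,

$$|T^h_\tau f(\xi)|\le C_l\langle\tau\xi\rangle^{-2}\big(|\hat f|*\langle\cdot\rangle^{-l}\big)(\xi).\tag{15}$$

Let $0\le\chi\le1$ be a smooth cutoff at scale $R\ge R_0+z(t)+1$, equal to $1$ on $|x|\le R$. With $h=\chi$, the constant in (15) and those below grow at most polynomially in $R$. By (14),

$$\widehat{\chi\Psi}(t,\xi)=-i\int_{-\infty}^0e^{i|\xi|^2\tau/2}\,T^\chi_\tau F(t+\tau)(\xi)\,d\tau .$$

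Split the integral at $\tau=-\tau_0$, with $\tau_0$ small and fixed, and write $\chi\Psi=\mathcal KF+\Psi^\flat$. Here $\mathcal KF$ comes from $\tau>-\tau_0$, and both terms are supported in $\operatorname{supp}\chi$.

The source $F(t+\tau)$ is supported in $|x|\le R+|\tau|$, while $|\chi_\tau(y)|\le C_l\langle\tau\rangle^{-3/2}\langle y/\langle\tau\rangle\rangle^{-l}$. Thus $\widehat{\Psi^\flat}$ decays faster than any power of $\xi$, and $\Psi^\flat$ is bounded in every $H^l$.

For $\mathcal K$, use (15) with the inequalities $\langle\xi\rangle^{1/2}\langle\tau\xi\rangle^{-2}\le C|\tau|^{-1/2}$ and $\int_{-1}^0\langle\tau\xi\rangle^{-2}d\tau\le C/\langle\xi\rangle$. For $f$ supported in $\operatorname{supp}\chi$ and $k\ge1$, they give

$$\|\mathcal Kf\|_{H^{l+1/2}}\le C\sup_{[t-\tau_0,t]}\|f\|_{H^l},\tag{16}$$

$$|\hat f|\le\langle\xi/k\rangle^3\ \Longrightarrow\ |\widehat{\mathcal Kf}|\le C\langle\xi\rangle^{-1}\langle\xi/k\rangle^3.\tag{17}$$

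Since $F=\mathcal N(\chi\Psi)$ and $\Psi$ is bounded, we can iterate (16) with the Moser composition estimate. If $\mathcal N\in C^{l+2}$, this gives

$$\|\chi\Psi(t)\|_{H^l}+\|F(t)\|_{H^l}\le C_lR^{C_l},\qquad t\le0.\tag{18}$$

The constants are uniform when $\mathcal N$ is bounded in $C^{l+2}$ on compact sets.

### Density near the midpoint

Let $\Psi$ be any zero-speed collision of the smooth pair $(W_0,N)$ in Lemma 3, and put $\rho=|\Psi|^2$. All constants in this section are independent of the choice of $\Psi$.

From $|\dot z|\le Ce^{-\kappa z}$ we get $z(t+\tau)\le z(t)+C\ln(2+|\tau|)$. Equations (14) and (18), with the dispersive estimate, then give $\|\Psi(t)\|_{W^{l,\infty}}\le C_lz^{C_l}$ for every $l$. Interpolating with $\|\varepsilon\|_2\le Cq^{11/8}$, which follows from (4), yields

$$\|\varepsilon\|_{C^2}\le Cq^{5/4}.$$

Fix $Z$ large, set $\nu=4Q(Z)^2$, and consider the times at which $|z-Z|\le1$. Write $S_0=Q_++Q_-$. On the set

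$$\Omega=\{\nu/2\le\rho\le2\nu\}\cup\{|x|\le1\}$$

we have $S_0\asymp\sqrt\nu$ and $|x|\le3Z$. There $\rho-S_0^2=O(\nu e^{-\kappa Z/5})$ in $C^2$.

By symmetry, take $x\in\Omega$ with $x_1\ge0$, so that $|x-z\mathbf e_1|=Z+O(1)$. The two droplets contribute to $\nabla_\perp S_0$ with the same sign, and hence

$$|\nabla_\perp S_0|\ge c\sqrt\nu\,|x_\perp|/Z .$$

If $|x_\perp|\le1$, there are two cases. Either $x_1=2Z+O(1)$, and then $|\partial_1S_0|\ge c\sqrt\nu$. Or $x_1=O(1)$, and then $\partial_1^2S_0\ge c\sqrt\nu$ gives $\partial_1S_0\ge c\sqrt\nu\,x_1$. Since $\nabla\rho(t,0)=0$ by symmetry, we conclude that

$$|\nabla\rho|\ge c\,\nu\min(|x|,1)/Z\quad\text{on }\Omega.\tag{19}$$

The origin is therefore the only critical point in $\Omega$, and it is nondegenerate.

Furthermore, $\rho(t,0)=4Q(z)^2(1+o(1))$ as $Z\to\infty$. While $z$ decreases through a short fixed interval centered at $Z$, this value increases overall and stays in $(0.8\nu,1.2\nu)$. At some time $t_0<0$ in that passage, $\partial_t\rho(t_0,0)>0$.

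We choose $\beta=1$ on $[0.8\nu,1.2\nu]$, with support in $[0.6\nu,1.9\nu]$. This choice depends only on $(W_0,N)$ and $Z$.

### Emission of fast atoms

*Proof of Lemma 3.* Put $a=\lambda^{-12}$. Suppose that, along a sequence $\lambda\to\infty$, the pair $(W_\lambda,N)$ has a zero-speed collision $\Psi$ with $\phi^+=0$. We suppress the index $\lambda$, and all constants are independent of it.

The nonlinearities $\mathcal N_\lambda$ are locally bounded in $C^{12}$ and vanish below a common density. By (18) and (1), $\partial_t^j\Psi$ is locally bounded in $H^{10-2j}$ for $j\le3$ and $t<0$. A subsequence thus converges in $C^2_{\rm loc}$ to a zero-speed collision of $(W_0,N)$.

Move the time $t_0$ of that limit to $0$. On a fixed interval around $t=0$, the bound (19) then holds on $\operatorname{supp}\beta(\rho)$ with a smaller $c$. Also, $\alpha=\partial_t\rho(0,0)$ has a positive limit. Define

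$$k^2=2\alpha\lambda,\qquad G=a\,\beta(\rho)\cos(\lambda\rho)\,\Psi,\qquad g=e^{-|x|^2/2}.$$

Then $F=\mathcal N_0(\Psi)+G$. Testing $\phi^+=\phi^-=0$ against $e^{ikx_2}g$ gives

$$\int_{\mathbb R}e^{ik^2t/2}\,T^g_tF(t)(k\mathbf e_2)\,dt=0.\tag{20}$$

We show that $G$ contributes at least $c\,ak^{-4}\asymp k^{-28}$ in modulus, and that everything else is smaller.

*Distant times.* Fix any $\tau_1>0$ and let $|t|\ge\tau_1$. We have $|g_t(y)|=\langle t\rangle^{-3/2}e^{-|y|^2/2\langle t\rangle^2}$. The region $|x_\perp|\le k|t|/2$ therefore contributes $O(e^{-ck^2})$ to (20).

In the remaining region, use $|F|\le C_s|\Psi|^s$. This holds for every $s\ge4$, because $\mathcal N_\lambda$ vanishes near zero. By (7), the contribution is smaller than any power of $1/k$. Only symmetry and the $H^1$ bound enter this step, so it covers the whole unknown future of the collision.

*Separating the response to the ripple.* For $|\xi|\le c\lambda$, stationary phase [21] and (19) give $|\hat G|\le Ca\lambda^{-3/2}$. For larger $\xi$ we have $|\hat G|\le Ca$. Together these give

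$$|\hat G(t,\xi)|\le Cak^{-3}\langle\xi/k\rangle^3.\tag{21}$$

We claim that near $t=0$ one can write $\chi\Psi=u+w$, with both terms supported in $\operatorname{supp}\chi$ and

$$\|u\|_{H^l}\le C,\qquad\|w\|_2\le Ca,\qquad|\hat w|\le Cak^{-3}\langle\xi\rangle^{-1}\langle\xi/k\rangle^3,\tag{22}$$

for $l=6,\frac{13}2,\dots,30$. For $l=6$, take $w=0$. Given (22) for some $l$, write

$$F=\mathcal N_0(u)+F_1+F_2+G,\qquad F_1=D\mathcal N_0(u)w,\qquad|F_2|\le C|w|^2 .$$

The coefficients of $D\mathcal N_0(u)$ are bounded in $H^6$, so their Fourier transforms are integrable against $\langle\xi\rangle^4$. Hence $\hat F_1$ obeys the same bound as $\hat w$. Also, $|\hat F_2|\le Ca^2$ and $\|F_1+F_2+G\|_2\le Ca$.

By (16), (17) and (21), the new functions

$$u_{\rm new}=\mathcal K\mathcal N_0(u)+\Psi^\flat,\qquad w_{\rm new}=\mathcal K(F_1+F_2+G)$$

satisfy (22) with $l+\frac12$. Each step shortens the time interval by $\tau_0$. Taking $\tau_0$ small, we reach $l=30$ on a fixed interval $|t|\le\tau_1$.

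By (15), the terms $\mathcal N_0(u)$, $F_1$ and $F_2$ contribute $O(k^{-31})$, $O(ak^{-5})$ and $O(a^2k^{-1})$ to (20) on this interval. All three are $o(ak^{-4})$.

*The resonant term.* Let $H(t)$ be the Hessian of $\rho(t,\cdot)$ at the origin. The phases in $T^g_tG$ are $\pm\lambda\rho-kx_2$. Each has a single critical point on the support, located at $\pm(k/\lambda)H^{-1}\mathbf e_2+O(\lambda^{-1})$. Stationary phase [21] gives

$$T^g_tG(k\mathbf e_2)=a\lambda^{-3/2}\sum_\pm e^{\pm i\lambda\rho(t,0)}B_\pm(t)\,\overline{g_t(-kt\mathbf e_2)}+O\big(a\lambda^{-2}\langle kt\rangle^{-2}\big),$$

where

$$B_\pm=\frac{(2\pi)^{3/2}\beta(\rho(t,0))\,\Psi(t,0)}{2|\det H|^{1/2}}\,\exp\Big(\pm\frac{i\pi}4\operatorname{sgn}H\mp i\alpha(H^{-1})_{22}\Big).$$

The functions $B_\pm$ are uniformly Lipschitz, and $|B_\pm(0)|\ge c$.

Substitute $t=s/k$ in (20), and let $\alpha_2=\partial_t^2\rho(0,0)$. For the upper sign the total phase contains the term $ks$, so that contribution is $o(ak^{-4})$ by the Riemann-Lebesgue lemma. For the lower sign the linear terms cancel, by the choice of $k$:

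$$\frac{k^2t}2-\lambda\rho(t,0)=-\lambda\rho(0,0)-\frac{\alpha_2}{4\alpha}s^2+O(|s|^3/k).$$

By dominated convergence, this contribution has modulus

$$\frac{a\lambda^{-3/2}}k\left(|B_-(0)|\,\bigg|\frac{2\pi}{1+i\alpha_2/2\alpha}\bigg|^{1/2}+o(1)\right)\ge c\,ak^{-4}.$$

This contradicts (20) for large $\lambda$, and Lemma 3 is proved. ∎
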